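# Lower bounds for the formula size of the majority function over finite bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is proved that over any finite basis the majority function of $n$ variables requires formulae of size $\Omega(n^{1+\varepsilon})$, where $\varepsilon>0$ depends on the basis. The previous bound, already for the basis of all 2-input functions, was $\Omega(n\log n)$. The new bound also holds for the counting function, for counting modulo any $q$ that is not a power of two, and for formulae that only approximate majority and take arbitrary linear functions as inputs.

## 1. Introduction

Let $B_k$, $k\ge2$, be the basis of all Boolean functions of at most $k$ variables. Let $L_B(f)$ be the least number of leaves in a formula for $f$ over a basis $B$, see [7]. We study lower bounds for the majority function $\mathrm{MAJ}_n$, the threshold functions $T_n^r$, and the function $\mathrm{MOD}_n^q$, which tests whether the sum of $n$ variables is divisible by $q$. For $n=2^j-1$ majority is the leading bit of the counting function $C_n$, so the bounds apply to $C_n$ too.

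Upper bounds for these functions have been improved many times. Using the carry save networks of [11], Sergeev [13] obtained $L_{B_2}(C_n)=O(n^{3.06})$. He later lowered the exponent to $3.03$ [14] and then below $3$ [15].

Lower bounds have lagged far behind. Khrapchenko's bound $\Omega(n^2)$ [8] holds over $\{\wedge,\vee,\neg\}$, but his method fails once $\oplus$ is available. Nechiporuk's method gives only linear bounds for symmetric functions, and the Hodes–Specker method gives $\Omega(n\log\log n)$ [12]. In 1982 Fischer, Meyer and Paterson [5] proved $\Omega(n\log n)$ over $B_2$, and Cherukhin [2] extended this to every finite basis. The information-theoretic approach of [9] also gains a logarithmic factor. These results left open whether all symmetric functions have formulae of size $O(n\log n)$ over $B_2$. We show that a power of $n$ is lost over every finite basis.

**Theorem.** *For every $k\ge2$ there is $\varepsilon>0$ with the following properties.*

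*(a) $L_{B_k}(T_n^r)=\Omega(nr^{\varepsilon})$ for $1\le r\le (n+1)/2$. In particular, $L_{B_k}(\mathrm{MAJ}_n)=\Omega(n^{1+\varepsilon})$.*

*(b) $L_{B_k}(\mathrm{MOD}_n^q)=\Omega(n^{1+\varepsilon})$ for every fixed $q$ that is not a power of two.*

*(c) Let $n$ be odd. Suppose that a formula over $B_k$, whose leaves are arbitrary polynomials of degree at most $p$ over $\mathbb F_2$, agrees with $\mathrm{MAJ}_n$ on a fraction $1/2+\delta$ of the inputs. Then it has $\Omega\big((\delta^{5/2}n/p^2)^{1+\varepsilon}\big)$ leaves.*

The dependence of $\varepsilon$ on $k$ is necessary. Each output of a $(k,\lceil\log_2(k+1)\rceil)$ carry save adder is one gate of $B_k$, and layers of these adders give formulae of size $n^{1+O(\log\log k/\log k)}$ for large $k$. The restriction on $q$ is also necessary, since recursive halving computes the $j$ lowest bits of $C_n$ with size $O(n\log^{j-1}n)$ for fixed $j$. Our proof uses compactness and gives no numerical value of $\varepsilon$.

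The starting point is Smolensky's observation [16, 17] that multiplication by $\mathrm{MAJ}_n$ raises the degrees of many polynomials by about $\sqrt n$. We regard the degree as a point in a space of nonpositive curvature, and measure how far multiplication by a function moves this point. The squared displacement is subadditive at every gate, which gives a linear lower bound.

The gain comes from the case of near equality. In characteristic two, a gate high in a formula can avoid a loss only if its inputs act on different parts of the space. In that case it does not produce larger changes of degree than its inputs do. The general plan, that a bounded alphabet cannot sustain an optimal square-root rate along a tree, has a precedent in the work of Jain, Koehler, Liu and Mossel [6] on reconstruction on trees.

Section 2 introduces the measure, Section 3 bounds it for formulae, and Section 4 derives the theorem. The case of near equality is treated in the Appendix.

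## 2. Degree functions

Let $K$ be a finite field of characteristic two, $\omega\in K\setminus\{0,1\}$, and $V$ a finite-dimensional space over $K$. No estimate below depends on $K$, $\omega$ or $\dim V$. The letter $C$ denotes constants depending at most on $k$.

A *degree function* is a map $\alpha:V\to\mathbb R\cup\{-\infty\}$ such that $\alpha(\sum c_ie_i)=\max\{\alpha(e_i):c_i\ne0\}$ for some basis $(e_i)$ with all $\alpha(e_i)$ real. Such a basis is called *orthogonal*, and the numbers $\alpha(e_i)$ are the *values* of $\alpha$. The level sets $\alpha_a=\{v:\alpha(v)\le a\}$ form a flag. Any two flags have a common adapted basis. Hence any two degree functions have a common orthogonal basis, and every subspace has an orthogonal complement.

In a common orthogonal basis put
$$d(\alpha,\beta)^2=\sum_i(\beta(e_i)-\alpha(e_i))^2,\qquad N(\alpha,\beta;s)=\#\{i:\beta(e_i)-\alpha(e_i)>s\}.$$
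The number $N(\alpha,\beta;s)$ is the least codimension of a subspace on which $\beta\le\alpha+s$. It is also the largest dimension of a subspace on whose nonzero vectors $\beta>\alpha+s$. So $N$ and $d$ do not depend on the basis, and
$$N(\alpha,\beta;s+s')\le N(\alpha,\nu;s)+N(\nu,\beta;s').\tag{1}$$
Counting basis vectors gives
$$\sum_i(\beta(e_i)-\alpha(e_i)-s)_+=\int\dim\big(\alpha_a/(\alpha_a\cap\beta_{a+s})\big)\,da.\tag{2}$$

We use the following known facts. With the metric $d$, the degree functions form a complete CAT(0) space, the vectorial Tits building of $GL(V)$ [3; 1, II.3 and II.10]. The midpoint $\pi$ of $\alpha$ and $\beta$ is obtained by averaging in a common orthogonal basis. Thus $\pi_c=\sum_{a+b=2c}\alpha_a\cap\beta_b$, and $\pi(v)\le(\alpha(v)+\beta(v))/2$ for all $v$. In any complete CAT(0) space the following statements hold [18].

- The midpoint satisfies
$$d(\nu,\pi)^2\le\tfrac12d(\nu,\alpha)^2+\tfrac12d(\nu,\beta)^2-\tfrac14d(\alpha,\beta)^2.\tag{3}$$
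- The distance between two midpoints is at most the average distance between the corresponding endpoints.
- In a quadrilateral, the sum of the squared diagonals is at most the sum of the squared sides.
- For a random point $\alpha$ with finite support, the function $\beta\mapsto\mathbb E\,d(\beta,\alpha)^2$ has a unique minimizer $\kappa$, the *barycenter*. Moreover, $\mathbb E\,d(\beta,\alpha)^2\ge d(\beta,\kappa)^2+\mathbb E\,d(\kappa,\alpha)^2$.

Fix a degree function $\nu$. We consider commuting idempotent operators on $V$. Any Boolean function of them is again an idempotent, with $\oplus$ as the sum and $\wedge$ as the product. In the application, $\nu$ is the degree of a polynomial and the operators are multiplications by Boolean functions.

For an idempotent $g$ put $u_g=1+\omega g$ and $\nu^g=\nu\circ u_g$. Composition with the invertible operator $u_g$ is an isometry. The positive differences between $\nu^g$ and $\nu$ in a common orthogonal basis are the *jumps* $\sigma_1\ge\sigma_2\ge\dots$ of $g$. Let $N_g(s)$ be the number of jumps exceeding $s$. Let $r_g(a,b)$ be the rank of $g:\nu_a\to V/\nu_b$. By (2), for $s\ge0$,
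$$R_g(s):=\sum_i(\sigma_i-s)_+=\int r_g(a,a+s)\,da.$$
In particular, $R_{g\oplus h}\le R_g+R_h$. The right side does not depend on $\omega$, and $u_g^{-1}$ has the form $1+\omega'g$. So the negative differences are exactly the numbers $-\sigma_i$. Define
$$D_\tau(g)=2\sum_i(\sigma_i-\tau)_+^2=4\int_\tau^\infty R_g(s)\,ds,\qquad D(g)=D_0(g)=d(\nu,\nu^g)^2,$$
$$\Gamma(g)=\sup_{s>0}\big(s^3R_g(s)\big)^{1/4}.$$
Since $i\sigma_i/2\le R_g(\sigma_i/2)$, we have
$$\sigma_i\le2\Gamma(g)\,i^{-1/4},\qquad\sum_{i\le m}\sigma_i\le3\Gamma(g)m^{3/4},\qquad \sum_{i\le m}\sigma_i^2\le8\Gamma(g)^2\sqrt m.\tag{4}$$

A degree function $\kappa$ is *split by $g$* if its level sets are $g$-invariant, that is, if $\kappa^g=\kappa$. In this case $D(g)\le4d(\nu,\kappa)^2$.

The midpoint $\pi^g$ of $\nu$ and $\nu^g$ is split by $g$. Indeed, let $v\in\nu_a\cap\nu^g_b$. Both $u_g^{-1}v$ and $u_g^2v$ lie in the span of $v$ and $u_gv$. Hence $\nu_b\cap\nu^g_a$ contains $u_g^{-1}v$ if $a\le b$, and contains $u_gv$ if $b\le a$. In either case $gv\in\pi^g_{(a+b)/2}$. By (3), every $\kappa$ split by $g$ satisfies
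$$d(\kappa,\pi^g)^2\le d(\kappa,\nu)^2-D(g)/4.\tag{5}$$

For commuting idempotents $g_1,\dots,g_t$ and $y\in\{0,1\}^t$, put $u^y=\prod u_{g_i}^{y_i}$ and $\nu^y=\nu\circ u^y$. The *center* of the family is the barycenter of $\nu^y$ for uniformly random $y$.

**Lemma 1.** *The center $\kappa$ is split by all $g_i$. For $S\subseteq\{1,\dots,t\}$ and any Boolean function $F$ of $g_1,\dots,g_t$,*
$$\mathbb E_y\,d(\nu^y,\nu^{y\oplus S})^2\le\sum_{i\in S}D(g_i),\tag{6}$$
$$D(F)\le4d(\nu,\kappa)^2\le2\,\mathbb E_{y,y'}\,d(\nu^y,\nu^{y'})^2\le\sum_iD(g_i).\tag{7}$$

*Proof.* Let $u=u_{g_i}$, and let $\kappa'$ be the midpoint of $\kappa\circ u^{-1}$ and $\kappa$. It is split by $g_i$. So, by (3), for every $\beta$,
$$d(\kappa',\beta\circ u)^2=d(\kappa',\beta)^2\le\tfrac12d(\kappa,\beta)^2+\tfrac12d(\kappa,\beta\circ u)^2.$$
Averaging over $\beta=\nu^y$ with $y_i=0$ shows that $\kappa'$ is also a barycenter. Hence $\kappa'=\kappa$.

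Inequality (6) is Enflo's cube inequality [4]. It follows by induction on $|S|$: for $S=S'\cup\{i\}$, average the quadrilateral inequality for $y$, $y\oplus S'$, $y\oplus S$, $y\oplus\{i\}$.

The first inequality in (7) holds because $\kappa$ is split by $F$. The second is the barycenter inequality, since all $\nu^y$ are equally far from $\kappa$. The third is the average of (6) over $S$. ∎

We will also *move $\nu$ by $\tau$ toward $\beta$*. This means replacing each value $\nu(e)$, in a common orthogonal basis, by the median of $\nu(e)-\tau$, $\beta(e)$ and $\nu(e)+\tau$. The result $\nu'$ satisfies $|\nu'-\nu|\le\tau$ and $\nu'_a=\nu_{a+\tau}\cap(\beta_a+\nu_{a-\tau})$. The rank of $g:A\to V/A'$ is subadditive under sums and under intersections of pairs $(A,A')$. Therefore
$$N_g(s+2\tau)\le N'_g(s),\qquad R'_g\le2R_g+R_g^{\beta},\tag{8}$$
where the prime refers to $\nu'$ and the superscript to $\beta$.

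The next proof is a form of Maz'ya's truncation argument for Sobolev inequalities.

**Lemma 2.** *Let $\Gamma(g_i)\le1$ for $i=1,\dots,t$. For every $\tau>0$ there is $\nu'$ such that $|\nu'-\nu|\le\tau$, $R'_{g_i}\le2R_{g_i}$, and every Boolean function $F$ of the $g_i$ has at most $10^4t^2/\tau^4$ jumps with respect to $\nu'$. Consequently, $\Gamma(F)\le C\sqrt t$.*

*Proof.* Let $m(\tau)$ be the minimum of $N(\nu,\kappa;\tau)+N(\kappa,\nu;\tau)$ over all $\kappa$ split by $g_1,\dots,g_t$. Move $\nu$ by $\tau$ toward a minimizer $\kappa$. The result $\nu'$ differs from $\kappa$ on $m(\tau)$ basis vectors. By (1), each $F$ has at most $m(\tau)$ jumps with respect to $\nu'$. By (8), $R'_{g_i}\le2R_{g_i}$.

By (4) and (7), the squared distance from $\nu'$ to its center is at most $6t\sqrt{m(\tau)}$. Thus
$$m(2\tau)\le6t\sqrt{m(\tau)}/\tau^2.$$
The finite number $A=\sup\tau^4m(\tau)$ therefore satisfies $A\le96t\sqrt A$, so $A\le10^4t^2$. The last assertion follows from $N_F(2\tau)\le m(\tau)$. ∎

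**Lemma 3.** *If $F$ is a Boolean function of $g,h_1,\dots,h_r$, then $D_\tau(F)\le D_\tau(g)+3\sum_iD(h_i)$.*

*Proof.* Move $\nu$ by $\tau/2$ toward $\pi^g$. Then $D'(g)\le4d(\nu',\pi^g)^2=D_\tau(g)$. By the property of midpoints, $D(h_i)$ does not increase when $\nu$ is replaced by $\pi^g$. So (8) gives $D'(h_i)\le3D(h_i)$ and $D_\tau(F)\le D'(F)$. It remains to apply (7) to $\nu'$. ∎

## 3. Formulae over $B_k$

Let $G(L)$ be the supremum of $\Gamma(F)$ over all $(V,\nu)$ and all formulae $F$ over $B_k$ with at most $L$ leaves, where the leaves are commuting idempotents with $\Gamma\le1$. Different leaves may be equal as operators, so we regard every formula as read-once. Lemma 2 gives $G(L)\le C\sqrt L$. In this section we prove
$$G(L)=O(L^\theta)\quad\text{for some }\theta=\theta(k)\in(0,1/2).\tag{9}$$

A *normalized system* consists of $(V,\nu)$, a number $m>0$, and commuting idempotents $x_1,\dots,x_t$, called inputs, with two properties: $\Gamma(x_i)^4\le m/t^2$, and every Boolean function of the inputs has at most $m$ jumps.

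A set of $\lambda t$ inputs, or a function $g$ of these inputs, is assigned the *weight* $\lambda$. Lemma 2 and (4) give
$$\Gamma(g)^4\le Cm\lambda^2,\quad D(g)\le Cm\lambda,\quad D_\tau(g)\le Cm\lambda^2/\tau^2,\quad D(g)\le D_\tau(g)+Cm\tau.\tag{10}$$
A set of inputs of weight $\lambda$ becomes a normalized system, with the same $m$, when $\nu$ is divided by $\sqrt\lambda$. This divides $D$ by $\lambda$.

We first treat very unbalanced parts of a formula. A *chain* is a composition of maps $y\mapsto a_i\oplus b_iy$, where $a_i$ and $b_i$ depend on a set of *side inputs*, and these sets are disjoint for different $i$. It computes $y\mapsto a\oplus by$, where $b=\prod b_i$ and $a=\bigoplus_i a_i\prod_{j<i}b_j$.

**Lemma 4.** *For every $\delta>0$ there is $C_\delta$ such that, in a normalized system, any chain whose side sets have total weight $w$ and individual weights at most $\lambda$ satisfies*
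$$D(a)+D(b)\le(\delta w+C_\delta\lambda)m.$$

*Proof.* By rescaling and (10), it suffices to take $w=1$ and prove $D(a)+D(b)=o(m)$ as $\lambda\to0$.

Let $b'$ be a product of some of the $b_i$. Let $f$ be the sum modulo two of a random subset of the corresponding functions $1\oplus b_i$. Then $\Gamma(f)^4\le Cm\lambda$, so $R_f(0)=o(m)$ by (4).

For any Boolean function $g$ of the inputs,
$$r_g(c,c)=\dim\nu_c-\dim(\nu_c\cap\ker g)-\dim(\nu_c\cap\operatorname{im}g).$$
This is a submodular function of the set $g^{-1}(1)\subseteq\{0,1\}^t$, and hence so is $R_g(0)$. The function $f$ vanishes where $b'=1$, and equals $1$ with probability $1/2$ at each other point. The Lovász extension of a submodular function is convex [10], so $R_{b'}(0)\le2\,\mathbb E R_f(0)=o(m)$. Since $D(b')\le4\tau R_{b'}(0)+Cm/\tau^2$ for every $\tau$, we get $D(b')=o(m)$. In particular, $D(b)=o(m)$.

For a fixed $j$, cut the chain into $j$ blocks of weight at most $2/j$. Then $a=\bigoplus_{i\le j}a'_ib'_i$, where $a_i'$ depends on block $i$ and $b_i'$ is a product of the kind just considered. Lemma 3 and (10) give
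$$D(a)\le Cm\tau+Cm/(j\tau^2)+o(m).$$
Now let $j\to\infty$ and then $\tau\to0$. ∎

The main lemma describes near equality in (7) at one gate. It is proved in the Appendix.

**Lemma 5.** *Consider a sequence of normalized systems. In each of them let $h_1,h_2,\dots$ be functions of disjoint sets of inputs, with the largest weight tending to zero along the sequence. Partition the indices into sets $I_1,\dots,I_k$. Let $g_j$ be a Boolean function of the $h_i$ with $i\in I_j$, and let $F$ be a Boolean function of $g_1,\dots,g_k$. If $D(F)\ge\sum_iD(h_i)-o(m)$, then for every fixed $\tau>0$*
$$D_\tau(F)\le\sum_jD_\tau(g_j)+o(m).$$

**Lemma 6.** *A read-once formula $T$ over $B_k$ in the $t$ inputs of a normalized system satisfies $D(T)=o(m)$, uniformly as $t\to\infty$.*

*Proof.* Let $c$ be the upper limit, as $t\to\infty$, of the supremum of $D(T)/m$. It is finite by (10). Take a sequence attaining $c$. By rescaling and (10), a subformula whose weight tends to $\ell$ satisfies $D\le(c\ell+o(1))m$.

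Call the maximal subformulae of weight at most $\xi$ the *$\xi$-pieces*. Denote them by $h_1,h_2,\dots$ in order of decreasing weight. Pass to a subsequence on which these weights have limits $\ell_1\ge\ell_2\ge\dots$, for each $\xi=1/2,1/3,\dots$. Missing pieces are given weight zero.

Fix $\xi$ and $J\ge k/\xi$. The *skeleton* is the union of the paths from the root to $h_1,\dots,h_J$. Every gate of weight greater than $\xi$ lies above a piece of weight greater than $\xi/k$, and hence belongs to the skeleton. So all the remaining pieces are attached directly to the skeleton. The skeleton branches at fewer than $J$ gates, and its other gates form at most $2J$ chains.

Thus $T$ is a function of $h_1,\dots,h_J$, of at most $kJ$ other pieces, and of the coefficients of these chains. By (7), (10) and Lemma 4,
$$c\le c\sum_{i\le J}\ell_i+\delta+O_\delta(J\ell_{J+1}).$$
The sequence $\ell_i$ is nonincreasing with sum at most $1$, so $J\ell_{J+1}\to0$. Assume $c>0$. Letting $J\to\infty$ and $\delta\to0$, we obtain $\sum_i\ell_i=1$.

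Bound the first $J$ pieces by $(c\ell_i+o(1))m$, bound the others by (10), and let $J\to\infty$. This gives
$$\sum_iD(h_i)\le D(T)+o(m).$$
This inequality holds for each fixed $\xi$, and hence also for the $\xi'$-pieces when $\xi'$ tends to zero slowly enough. Let $F$ be a gate of weight greater than $\xi$. The formula $T$ is a function of $F$ and of the $\xi'$-pieces outside $F$. So (7) shows that $D(F)$ is at least the sum of $D$ over the $\xi'$-pieces below $F$, up to $o(m)$. Thus Lemma 5 applies to $F$.

Now go up the skeleton, using Lemma 5 at the boundedly many branching gates and Lemma 3 at the others. We get
$$D_\tau(T)\le\sum_{i\le J}D_\tau(h_i)+3\sum_{i>J}D(h_i)+o(m).$$
By (10) and $\sum\ell_i=1$, it follows that $c\le C\big(\tau+\xi/\tau^2+\sum_{i>J}\ell_i\big)$. Letting $J\to\infty$, $\xi\to0$ and $\tau\to0$ in this order gives $c=0$. ∎

*Proof of (9).* Let $T$ have $t$ leaves with $\Gamma\le1$. For any $\tau>0$ take $\nu'$ from Lemma 2. The degree function $\nu'/\tau$ gives a normalized system with $m=10^4t^2/\tau^4$. By Lemma 6, $D'(T)=o(t^2/\tau^2)$ uniformly in $\tau$. Hence
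$$R_T(4\tau)\le R'_T(2\tau)\le D'(T)/(8\tau)=o(t^2/\tau^3),$$
which means that $G(t)=o(\sqrt t)$.

Next we show that $G(L)\le G(Ct)\,G(L/t)$ for $L\ge kt$. In a formula with at most $L$ leaves, call a gate heavy if it has more than $L/(kt)$ leaves below it. At most $2kt$ heavy gates have either no heavy input or several heavy inputs. The other heavy gates form at most $2kt$ chains. These can be cut greedily into $O(kt)$ segments with at most $L/t$ side leaves each.

A segment computes $y\mapsto f_0\oplus y(f_0\oplus f_1)$, where $f_0$ and $f_1$ result from substituting constants for $y$ and have size at most $L/t$. So the whole function is computed by a formula with at most $Ct$ leaves, each of which is a formula of size at most $L/t$. The inequality follows by scaling $\nu$.

Finally, fix $t>4$ so large that $G(Ct)\le\sqrt t/2$. Iteration gives (9) with $\theta=1/2-1/\log_2t$. ∎

## 4. Formulae for symmetric functions

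Put $1+\varepsilon=1/(2\theta)$. Let $n=2l+1$, let $V$ be the space of all functions $\{0,1\}^n\to K$, and let $\nu$ be the degree of the multilinear polynomial. Boolean functions act on $V$ by multiplication.

We begin with (c). Multiplication by a polynomial of degree at most $p$ has at most $2^n$ jumps, each at most $p$. By (9), a formula $F$ with $L$ such leaves satisfies
$$\Gamma(F)^4=O(L^{4\theta}p^42^n).\tag{11}$$

For the lower bound we use Smolensky's argument [17]. Any function on a Hamming ball of radius $l$ agrees there with a polynomial of degree at most $l$. The function $f=\mathrm{MAJ}_n$ is the indicator of such a ball, and so is $1\oplus f$. Therefore
$$V=\nu_l+f\nu_l.\tag{12}$$

Multiplication by $F-f$ has rank at most $(1/2-\delta)2^n$. Put $s=\delta\sqrt n/4$. Since $\binom nj\le2^n/\sqrt n$, for $l\le a\le l+s$ we have
$$r_F(a,a+s)\ge\dim(V/\nu_{l+2s})-(1/2-\delta)2^n\ge\delta2^{n-1}.$$
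Hence $\Gamma(F)^4\ge s^3R_F(s)=\Omega(\delta^5n^22^n)$. Together with (11), this proves (c).

For (a), take a formula of size $L$ for $T_n^r$. Keep the $2r-1$ least frequent variables and set the others to zero. The result is a formula for $\mathrm{MAJ}_{2r-1}$ of size at most $L(2r-1)/n$, to which (c) applies.

For (b), choose $K$ containing an element $\zeta\ne1$ with $\zeta^q=1$. This is possible because $q$ has an odd prime divisor. The functions $\zeta^{x_i}$ and $\zeta^{-x_i}$ have degree one, and the products of distinct $\zeta^{x_i}$ span $V$. So $f=\zeta^{x_1+\dots+x_n}$ satisfies (12), as in [16].

This $f$ is a linear combination of the $q$ indicators of the residues of $x_1+\dots+x_n$. Rank is subadditive, so the calculation above gives $\Gamma^4=\Omega(n^22^n)$ for one of these indicators. Each of them is a subfunction of $\mathrm{MOD}^q_{n+q}$, and (11) completes the proof of the theorem. ∎

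## Appendix

Here we prove Lemma 5. We may pass to subsequences freely. For subspaces, write $U\approx U'$ if $\dim((U+U')/(U\cap U'))=o(m)$. This relation is preserved by a bounded number of sums and intersections. For degree functions, write $\alpha\approx\beta$ if $d(\alpha,\beta)^2=o(m)$. We often use the following consequence:

$(*)$ If $\alpha\approx\beta$, then for every fixed $\gamma>0$ we have $|\alpha-\beta|\le\gamma$ on the nonzero vectors of a subspace of codimension $o(m)$.

Let $\mathbf 0$ be the degree function with all values zero, and put $\|\alpha\|=d(\alpha,\mathbf 0)$.

### 1. Moving the center to zero

Let $\kappa$ be the center of the family $(h_i)$, and let $\pi=\pi^F$. By (7) and the hypothesis, $4d(\nu,\kappa)^2=D(F)+o(m)$. So $\kappa\approx\pi$ by (5). Choose $\eta\to0$ and $\gamma=o(\eta)$ with $d(\kappa,\pi)^2=o(\gamma^2m)$.

Take a randomly shifted grid of step $\eta$ on the real line. For a grid point $c$ put
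$$\delta_c=\dim\big(\pi_{c-\gamma}/(\pi_{c-\gamma}\cap\kappa_c)\big)+\dim\big(\kappa_c/(\kappa_c\cap\pi_{c+\gamma})\big).$$
By (2), the mean of $\sum_c\delta_c$ is at most $d(\kappa,\pi)^2/(\gamma\eta)=o(m)$. Fix a common orthogonal basis of $\nu$ and $\nu^F$. At most $m$ of its vectors $e$ carry jumps, and on average only $o(m)$ of these have $\pi(e)$ within $\gamma$ of the grid. Fix a grid for which both counts are $o(m)$.

All $h_i$ act on the space
$$\bar V=\bigoplus_c\kappa_c/\kappa_{c-\eta}.$$
On each summand take the degree function induced by $\nu$, that is, the minimum over a coset, and subtract $c$. Then apply the map $s\mapsto\operatorname{sgn}(s)(|s|-2\eta)_+$ to its values. Call the direct sum of the results $\bar\nu$.

The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks. A nondecreasing 1-Lipschitz change of values does not increase jumps. Hence $\bar R_g\le R_g$ for every Boolean function $g$ of the $h_i$.

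For $F$ there is almost no loss. Fix $s>4\eta$ and a grid point $c$. Let $U$ be spanned by the basis vectors with
$$\nu^F(e)-\nu(e)>s,\qquad c-\eta+\gamma<\pi(e)\le c-\gamma,$$
and let $P$ be the coordinate projection onto $U$. Then $U\cap\kappa_c$ has codimension at most $\delta_c$ in $U$, and $\dim P\kappa_{c-\eta}\le\delta_{c-\eta}$.

Let $U'$ be a $\nu^F$-orthogonal complement of $P\kappa_{c-\eta}$ in $U$. For nonzero $v\in U'\cap\kappa_c$ and any $v'\in\kappa_{c-\eta}$,
$$\nu^F(v+v')\ge\nu^F(v+Pv')\ge\nu^F(v)>\nu(v)+s.$$
So $U'\cap\kappa_c$ embeds in $\kappa_c/\kappa_{c-\eta}$, and the induced functions differ by more than $s$ on its image. Summing over $c$ gives $\bar N_F(s-4\eta)\ge N_F(s)-o(m)$, uniformly in $s$. Since $N_F(s)\le\min(m,Cm/s^4)$, we obtain $\bar D_\tau(F)\ge D_\tau(F)-o(m)$ for every fixed $\tau\ge0$.

It is therefore enough to prove the conclusion of Lemma 5 for $\bar\nu$. In a common orthogonal basis of $\nu$ and $\kappa$, the values of $\bar\nu$ are at most $(|\nu(e)-\kappa(e)|-\eta)_+$ in absolute value. The nonzero differences between $\nu$ and $\pi$ are the halved jumps of $F$, taken with both signs. Use (1), (4) and (7), and write $(V,\nu)$ for $(\bar V,\bar\nu)$ from now on. We have the following properties.

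- The numbers $D(F)$, $4\|\nu\|^2$, $\sum_jD(g_j)$ and $\sum_iD(h_i)$ are $O(m)$ and agree up to $o(m)$.
- The function $\nu$ has $O(m)$ nonzero values. For fixed $H$, the sum of the squares of its values outside $[-H,H]$ is $O(m/H^2)+o(m)$.
- All the original upper bounds on $\Gamma$ remain valid, and every Boolean function of the $h_i$ has $O(m)$ jumps.

### 2. A common basis

Consider the points $\nu^y$, $y\in\{0,1\}^k$, for the family $g_1,\dots,g_k$. Let $\bar y$ be the vertex opposite to $y$, and let $\pi^y$ be the midpoint of $\nu^y$ and $\nu^{\bar y}$. Put $\langle\alpha,\beta\rangle=\sum\alpha(e)\beta(e)$, computed in a common orthogonal basis.

All inequalities in (7) for this family are tight up to $o(m)$. Since $k$ is fixed, so are those in (6). Together with (3), this gives
$$\pi^y\approx\mathbf 0\ \text{ for all }y,\qquad\sum_{y,y'}\langle\nu^y,\nu^{y'}\rangle=o(m).\tag{13}$$
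We will deduce that the $\nu^y$ are close to functions with one common orthogonal basis.

For a subspace $U$, let $\alpha[U]$ be the sum of the values of the restriction of $\alpha$ to $U$. These values form a submultiset of the values of $\alpha$. Also, $\alpha[U]\le\sum\alpha(v_i)$ for any basis $(v_i)$ of $U$. Hence
$$\Delta_y(U):=\nu^y[U]+\nu^{\bar y}[U]-2\pi^y[U]\ge0,\qquad\Delta_y(V)=0.$$
For large $H$ we have $\langle\beta,\alpha\rangle=H\alpha[V]-\int_{-\infty}^H\alpha[\beta_b]\,db$. So (13) yields
$$\sum_{y,y'}\int\Delta_y(\nu^{y'}_b)\,db=\sum_{y,y'}\big(2\langle\nu^{y'},\pi^y\rangle-\langle\nu^{y'},\nu^y\rangle-\langle\nu^{y'},\nu^{\bar y}\rangle\big)=o(m).\tag{14}$$

The function $\pi^y$ has $O(m)$ nonzero values and $\pi^y\approx\mathbf0$. So $|\pi^y[U']|=o(m)$ uniformly over all subspaces $U'$. Let $(v_i)$ be a basis of $U$ orthogonal for both $\nu^y$ and $\nu^{\bar y}$. Every partial sum of the numbers $\nu^y(v_i)+\nu^{\bar y}(v_i)$ is then at least $-o(m)$. Consequently,
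$$\sum_i|\nu^y(v_i)+\nu^{\bar y}(v_i)|\le\Delta_y(U)+o(m).\tag{15}$$
The left side is the integral over $s$ of the number of $v_i$ lying in both or in neither of $\nu^y_s$ and $\nu^{\bar y}_{-s}$.

Fix an integer $H$ and divide $[-H,H]$ into intervals of length $1/H$. For each pair $\{y,\bar y\}$ choose independently one random point $s$ in each interval, and mark the subspaces $\nu^y_s$ and $\nu^{\bar y}_{-s}$. By (14) and (15), the points can be chosen so that
$$\nu^y_s\cap\nu^{\bar y}_{-s}\approx0,\qquad U\approx(U\cap\nu^y_s)+(U\cap\nu^{\bar y}_{-s})$$
whenever $U$ is $V$ or a subspace marked by another chosen point.

For each chosen point take a projection with image $\approx\nu^y_s$ and kernel $\approx\nu^{\bar y}_{-s}$. Call these boundedly many projections $P_1,P_2,\dots$. Each preserves the image and the kernel of every other one, up to dimension $o(m)$. So their commutators have rank $o(m)$.

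Let $P_S$ be the ordered product of the $P_i$ with $i\in S$. The vectors $v$ satisfying $P_iP_Sv=P_{S\cup\{i\}}v$ for all $i,S$ form an invariant subspace of codimension $o(m)$ on which the projections commute. Diagonalize them there and extend to a basis of $V$. Every marked subspace is then $\approx$ a coordinate subspace.

Round the values of $\nu^y$ by a step function whose breakpoints are the marked levels, keeping zero values equal to zero. This moves $\nu^y$ by a squared distance $O(m/H^2)+o(m)$. Then replace its level sets by the nearby coordinate subspaces, made nested by taking successive sums. By (2), and because the values are now bounded, this moves it by a squared distance $o(m)$. Letting $H$ grow slowly, we obtain functions $\psi^y\approx\nu^y$ with a common orthogonal basis.

For each vector $e$ of this basis, expand $y\mapsto\psi^y(e)$ in the characters of the cube, with coefficients $\hat\psi_e(S)$. Up to $o(m)$, Parseval's identity and (13) give
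$$\sum_{e,S}\hat\psi_e(S)^2=\|\nu\|^2,\qquad\sum_{e,S}|S|\hat\psi_e(S)^2=\tfrac14\sum_jD(g_j)=\|\nu\|^2,\qquad\sum_e\hat\psi_e(\emptyset)^2=0.$$
So the coefficients with $|S|\ne1$ contribute $o(m)$. Put $z_j(e)=\hat\psi_e(\{j\})$, and identify a real function on this basis with the degree function it defines. Then
$$\nu^y\approx\sum_j(-1)^{y_j}z_j.\tag{16}$$

Place mass $1/m$ at each nonzero point $z(e)\in\mathbb R^k$. Since $\sum_e|z(e)|^2=O(m)$, a subsequence of these measures converges vaguely to a measure $M$ on $\mathbb R^k\setminus\{0\}$, and no mass escapes to infinity. By (5) we have $\pi^F\approx\mathbf 0$. So (1) and (16) show that, for almost all $s>0$,
$$\frac{2N_F(s)}m\to M\Big\{2\Big|\sum_jz_j\Big|>s\Big\},\qquad\frac{2N_{g_j}(s)}m\to M\{2|z_j|>s\}.$$

We will prove that $M$ is supported on the coordinate axes. Then $N_F(s)=\sum_jN_{g_j}(s)+o(m)$ for almost all $s$. All these counts are $O(m\min(1,s^{-4}))$, so Lemma 5 follows by dominated convergence.

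### 3. A forbidden region

*The support of $M$ contains no point $z^*$ with $|z^*_1|>\sum_{j>1}|z_j^*|>0$.* This is the step that depends on the characteristic being two.

Suppose that $z^*$ is such a point. Put $w_j=2|z_j^*|$, $W=\sum w_j$ and $A=\{j:w_j>0\}$, so that $W/2<w_1<W$. Let $\deg_w$ be the degree of a multilinear polynomial when variable $j$ has degree $w_j$. Fix a sufficiently small $\gamma>0$.

There are $\Omega(m)$ basis vectors with $z(e)$ near $z^*$. By (16) and $(*)$, there is a subspace of dimension $\Omega(m)$ on which $\nu^y\le\sum_j(-1)^{y_j}z_j^*+\gamma$ for all $y$. Let $U$ be its image under $u^{y^*}$, where $y^*$ minimizes the right side.

Each operator $u^y(u^{y^*})^{-1}$ is a product of factors $u_{g_j}^{\pm1}$ over the coordinates where $y$ and $y^*$ differ. The monomial $\prod_{j\in S}g_j$ is a linear combination of such products over subsets of $S$. Hence, for every multilinear $Q$,
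$$\nu\big(Q(g_1,\dots,g_k)v\big)\le\deg_wQ-W/2+\gamma\qquad(v\in U).\tag{17}$$

Project $U$ onto a suitable joint eigenspace of the $g_j$ with $j\notin A$. This preserves (17) and keeps $\dim U=\Omega(m)$. On this eigenspace $F$ is a Boolean function $\varphi$ of the $g_j$ with $j\in A$.

First suppose that $\varphi=g_1\oplus\varphi'$, where $\varphi'$ does not depend on $g_1$. Then $\deg_w\varphi=w_1$. By (17), on $U$ we have
$$\pi^F\le(\nu+\nu^F)/2\le(w_1-W)/2+\gamma<0.$$
This contradicts $\pi^F\approx\mathbf 0$.

Otherwise some assignment to the variables in $A\setminus\{1\}$ makes $\varphi$ constant. Let $Q$ be the indicator of this assignment. The operator $F$ is scalar on $QU$, so on this subspace
$$\pi^F\le\nu\le W/2-w_1+\gamma<0.$$
Therefore $\dim QU=o(m)$, and $Q$ annihilates a subspace $U'\subseteq U$ of dimension $\Omega(m)$.

On $U'$, the relation $g_1Qv=0$ expresses the monomial $\prod_{j\in A}g_j$ through its proper submonomials. So (17) gives $\nu^{(1,\dots,1)}\le W/2-\min_Aw_j+\gamma$ on $U'$, while $\nu\le-W/2+\gamma$ there. The midpoint of these two functions is thus bounded by a negative constant on $U'$, contrary to (13).

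### 4. Absence of gaps

*Let $z^*$ lie in the support of $M$ and have a nonzero coordinate other than $z_j^*$. Then the point obtained by replacing $z_j^*$ with any number strictly between $z_j^*$ and $0$ also lies in the support.* Here we use the assumption that the weights $\lambda_i$ of the $h_i$ tend to zero.

Let $\mathcal S$ be the set of degree functions split by all $h_i$ with $i\in I_j$. It is closed under midpoints and under composition with each $u^y$. We have $D(g_j)=\sum_{i\in I_j}D(h_i)+o(m)$. So (7) and (5) show that $\pi^{g_j}$ is $\approx$ the center of these $h_i$, which belongs to $\mathcal S$. By (16), each function $\sum_{l\ne j}\pm z_l$ is $\approx$ a member of $\mathcal S$. Taking midpoints, we see that the same holds for $z_l$ and $-z_l$, for every $l\ne j$.

Exchanging $\nu$ and $\nu^{g_j}$ if necessary, assume $z_j^*<0$. Suppose that the point obtained by replacing $z_j^*$ with $a\in(z_j^*,0)$ is outside the support. Choose $\delta>0$ such that the closed cube of half-side $3\delta$ about this point misses both the support and the origin, and such that $z_j^*<a-3\delta$ and $a+3\delta<0$.

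Take a box about $(z_l^*)_{l\ne j}$ of half-side at most $\delta/k$. Choose it so that its faces define $M$-null hyperplanes missing the origin. Intersect the level sets, corresponding to these faces, of the members of $\mathcal S$ close to $\pm z_l$. This gives a subspace $Y$ invariant under all $h_i$ with $i\in I_j$. By $(*)$ and the choice of faces, $Y$ is $\approx$ the span of the basis vectors for which $(z_l(e))_{l\ne j}$ lies in the box.

Put $b=a+\sum_{l\ne j}z_l^*$. All but $o(m)$ of these basis vectors satisfy $|\sum_lz_l(e)-b|>2\delta$. Hence the restriction of $\nu$ to $Y$ has only $o(m)$ values in $[b-\delta,b+\delta]$. The basis vectors near $z^*$, together with $(*)$, give a subspace of $Y$ of dimension $\Omega(m)$ on whose nonzero vectors $\nu<b-\delta$ and $\nu^{g_j}>b+\delta$.

Define a degree function $\beta$ on $Y$ by replacing each value of $\nu$ with the nearest point of $[b-\delta,b+\delta]$. With respect to $\beta$, the operator $g_j$ has $\Omega(m)$ jumps equal to $2\delta$. So
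$$D^\beta(g_j)=\Omega(m).$$

On the other hand, for $i\in I_j$ we have $\Gamma^\beta(h_i)^4\le\Gamma(h_i)^4\le Cm\lambda_i^2$. A jump smaller than $2\delta$ involves a value strictly inside the interval. So $h_i$ has $o(m)$ such jumps, uniformly in $i$, and by (4) they contribute $o(m)\lambda_i$ to $D^\beta(h_i)$. Again by (4), the number of jumps equal to $2\delta$ is $O(m\lambda_i^2/\delta^4)$. Since $\sum\lambda_i\le1$ and $\max\lambda_i\to0$, inequality (7) on $Y$ gives
$$D^\beta(g_j)\le\sum_{i\in I_j}D^\beta(h_i)=o(m),$$
a contradiction.

To finish, suppose that a point of the support has two nonzero coordinates. Renumber so that one of them is the first. Shrink the other nonzero coordinates one at a time, keeping them nonzero. The point stays in the support and eventually enters the region excluded in part 3. Hence $M$ is supported on the axes, and Lemma 5 is proved. ∎
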